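\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathrm G_2}\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\PD}{PD}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Circle bundles and continuous symmetries of closed $\G$--structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A torsion-free $\G$--structure on a compact simply connected manifold has no continuous symmetries. We show that a closed $\G$--structure can have them: infinitely many compact simply connected $7$--manifolds carry one which is invariant under a free circle action. The quotients are simply connected non-K\"ahler $6$--manifolds with a closed $\mathrm{SL}(3,\C)$--structure tamed by a symplectic form. They are made by gluing K\"ahler pieces to their complex conjugates across circle bundles over a K3 surface.

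We also find all exceptions to Bochner's bound. The automorphism group of a closed $\G$--structure on a compact manifold has dimension $k\leq b_1$, unless $(k,b_1)$ is $(1,0)$ or $(2,1)$, and both cases occur.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Calvo-Andrade, Rodr\'iguez D\'iaz and S\'a Earp \cite{CRS} study $\G$--geometry on simply connected $7$--manifolds by twisting the product of a circle and a Calabi-Yau threefold $(V,\omega,\Omega)$. On a circle bundle with connection $\theta$ and curvature $d\theta=\omega$, they consider
\begin{equation}\label{eq:ansatz}
\varphi=\theta\wedge\omega+\Im\Omega .
\end{equation}
The twist kills the fibre in the fundamental group and keeps it as a symmetry. The structure is coclosed, because $d\theta\wedge\Omega=0$, but it is not closed. We use the same twist, first over a K3 surface and then over a $6$--manifold, to answer a question about \emph{closed} $\G$--structures. Manifolds are connected throughout, and those in the three theorems have no boundary.

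\subsection{Symmetries of closed $\G$--structures}

Let $\varphi$ be a $\G$--structure with $d\varphi=0$ on a compact $7$--manifold $M$, and let $k$ be the dimension of the compact Lie group $\Aut(M,\varphi)$. If $\varphi$ is torsion-free, its metric is Ricci-flat and Bochner's theorem gives $k=b_1(M)$. Otherwise, Podest\`a and Raffero \cite{PR} prove that the identity component is a torus, with $k\leq\min\{6,b_2(M)\}$. Structures with $T^3$--symmetry have recently been studied by Yao and Zhou \cite{YZ}.

These results leave open whether $k$ can be positive when $M$ is simply connected. To our knowledge, all previous compact examples with $k>0$, such as products with a circle and nilmanifolds, have $b_1>0$; see the survey \cite{FR}, and \cite{MM} for the simply connected case. We answer the question as follows.

\begin{theorem}\label{thm:main}
There are compact simply connected $7$--manifolds $M_n$, $n\geq1$, with $b_2(M_n)\geq n$, each carrying a closed $\G$--structure invariant under a free circle action.
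\end{theorem}

No larger connected group can act on a simply connected example. In fact Bochner's bound survives as an inequality, with exactly two exceptions (Section \ref{sec:sym}):

\begin{theorem}\label{thm:bochner}
Let $\varphi$ be a closed $\G$--structure on a compact $7$--manifold $M$, and $k=\dim\Aut(M,\varphi)$. Then
$$
k\leq b_1(M)\qquad\text{or}\qquad (k,b_1(M))\in\{(1,0),(2,1)\}.
$$
Each of the two exceptional pairs occurs on infinitely many homotopy types.
\end{theorem}

\subsection{Tamed $\mathrm{SL}(3,\C)$--structures on non-K\"ahler $6$--manifolds}

To correct \eqref{eq:ansatz} to a closed form by a term from the base, the Euler class $e$ must satisfy $e\cup[\omega]=0$. This condition is familiar from the work of Apostolov and Salamon \cite{AS} and of Foscolo, Haskins and Nordstr\"om \cite{FHN}, who solve it over noncompact threefolds. Over a compact K\"ahler threefold, the hard Lefschetz theorem forces $e$ to be torsion. We therefore replace $V$ by a manifold with a \emph{tamed closed $\mathrm{SL}(3,\C)$--structure}, in the sense of Donaldson \cite{Don} (Definition \ref{def:tamed}).

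Non-K\"ahler examples of these are known on nilmanifolds and solvmanifolds \cite{CT,FS}. Simply connected non-K\"ahler symplectic $6$--manifolds with $c_1=0$ were found by Fine and Panov \cite{FP}. We need simple connectivity, the closed $3$--form and a failure of hard Lefschetz all at once (Section \ref{sec:six}):

\begin{theorem}\label{thm:six}
For every $n\geq1$ there is a compact simply connected $6$--manifold $X_n$ with $b_2(X_n)\geq n+1$, carrying a tamed closed $\mathrm{SL}(3,\C)$--structure and a primitive class $e\in H^2(X_n;\Z)$ such that
$$
e\cup x=0\quad\text{for all }x\in H^2(X_n;\R).
$$
In particular, $X_n$ is not homotopy equivalent to a compact K\"ahler manifold.
\end{theorem}

Several ingredients of the construction are borrowed. Chaining pieces with a circle action, so that the reduced symplectic class returns to its initial value, is an idea of McDuff \cite{McD}. K3 surfaces were used as reduced spaces by Kotschick \cite{Kot} and Tolman \cite{Tol}. Matching by hyperk\"ahler rotation comes from twisted connected sums \cite{Kov}, and our end caps are those of Kovalev and Lee \cite{KL}. The new points are that a closed definite $3$--form can be carried through such a chain, and that capping the chain makes the cubic form degenerate.

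\section{Geometric structures on circle bundles}

We record two versions of the twisting construction, in dimensions seven and six.

\subsection{Tamed pairs and $\G$--geometry}

A real $3$--form $\rho$ on a $6$--dimensional vector space is \emph{definite} if it is the real (equivalently, imaginary) part of a nonzero $(3,0)$--form for some complex structure $J$. It determines $J$ up to sign.

\begin{definition}\label{def:tamed}
A pair $(\omega,\rho)$ of a $2$--form and a definite $3$--form is \emph{tamed} if $\omega(v,Jv)>0$ for all $v\neq0$, for one of the two choices of $J$. A \emph{tamed closed $\mathrm{SL}(3,\C)$--structure} on a $6$--manifold, or \emph{tamed structure} for short, is a pair of closed forms which is tamed at each point.
\end{definition}

Being tamed is an open condition, unaffected by changing the sign of either form. A K\"ahler form and the imaginary part of a holomorphic volume form give a tamed structure; Ricci-flatness is not required. We use the following linear algebra \cite[\S2.1]{Don}:
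\begin{equation}\label{eq:don}
dt\wedge\omega+\rho\ \text{ is a $\G$--form on }\R\oplus\R^6
\quad\Longleftrightarrow\quad(\omega,\rho)\text{ is tamed}.
\end{equation}

\begin{proposition}\label{prop:bundle}
Let $(\omega,\rho)$ be a tamed structure on a compact manifold $X$, and $M\to X$ a principal circle bundle whose Euler class satisfies $e\cup[\omega]=0$ in real cohomology. Then $M$ has an invariant closed $\G$--structure. If a circle action on $X$ preserves $(\omega,\rho)$ and lifts to the principal bundle, the structure can be chosen $T^2$--invariant.
\end{proposition}

\begin{proof}
Choose a connection $\eta$ and a $3$--form $\xi$ on $X$ with $d\xi=-d\eta\wedge\omega$. Then
$$
\varphi_t=t\,\eta\wedge\omega+(\rho+t\xi)
$$
is closed. For small $t>0$ the pair $(\omega,\rho+t\xi)$ is tamed, so $\varphi_t$ is a $\G$--structure by \eqref{eq:don}. For the last statement, average first $\eta$ and then $\xi$.
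\end{proof}

\subsection{Necks over the Fermat quartic}

Let $S=\{z_0^4+z_1^4+z_2^4+z_3^4=0\}\subset\mathbb P^3$, with the involution $\iota\colon z_0\mapsto-z_0$. Let $h$ be the Ricci-flat K\"ahler form in the hyperplane class, and $\sigma+i\tau_0$ a holomorphic $2$--form with $\sigma^2=\tau_0^2=h^2$. Then $(h,\sigma,\tau_0)$ is a hyperk\"ahler triple, and
$$
\iota^*h=h,\qquad \iota^*(\sigma+i\tau_0)=-(\sigma+i\tau_0).
$$
Since $S$ has Picard number $20$ (see \cite{Huy}), the plane spanned by $[\sigma]$ and $[\tau_0]$ is rational. We fix the phase so that $[\tau_0]$ is proportional to a rational class. Then
$$
\Pi=\R h\oplus\R\tau_0,\qquad\text{oriented by }(h,\tau_0),
$$
is a plane of closed forms whose image in $H^2(S;\R)$ is rational. Every $\alpha\in\Pi$ satisfies $\alpha\wedge\sigma=0$. Pullbacks are omitted from the notation.

\begin{lemma}\label{lem:neck}
Let $P\to S$ be a circle bundle with a connection $\theta$ whose curvature $F=d\theta$ lies in $\Pi$. For $r$ in an interval $I$, let $\alpha_r=\alpha_0+rF\in\Pi$, and let $\beta_r\in\Pi$ be a smooth path such that $(\alpha_r,\beta_r)$ is always a positive basis. Then
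\begin{equation}\label{eq:neck}
\omega=dr\wedge\theta+\alpha_r,\qquad\rho=\theta\wedge\sigma+dr\wedge\beta_r
\end{equation}
is a tamed structure on $P\times I$.
\end{lemma}

\begin{proof}
We have $d\omega=-dr\wedge F+dr\wedge F=0$ and $d\rho=F\wedge\sigma=0$. At a point, write $dt\wedge\alpha_r+dr\wedge\beta_r=e^1\wedge h+e^2\wedge\tau_0$. Then $e^1\wedge e^2=D\,dt\wedge dr$, where $D=\det(\alpha_r,\beta_r)>0$, and
$$
dt\wedge\omega+\rho=D^{-1}e^1\wedge e^2\wedge\theta+e^1\wedge h+e^2\wedge\tau_0+\theta\wedge\sigma .
$$
Rescaling $e^1,e^2,\theta$ by $D^{-1/3}$ and the triple by $D^{1/3}$ reduces us to $D=1$. The form is then the standard one,
$$
e^1\wedge(e^2\wedge\theta+h)+\Im\big((e^2+i\theta)\wedge(\sigma+i\tau_0)\big),
$$
and \eqref{eq:don} applies.
\end{proof}

We call \eqref{eq:neck} a \emph{neck}. A boundary collar of this form is an \emph{exit} if $r$ increases towards the boundary, and an \emph{entrance} otherwise.

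\begin{lemma}\label{lem:glue}
Consider an exit and an entrance with the same $(P,\theta)$. Suppose that, after translating their coordinates, their boundaries lie at $r_0<r_1$ respectively, and that their forms $\alpha_r$ belong to one affine path which does not vanish on $[r_0,r_1]$. Then they can be joined by a neck $P\times[r_0,r_1]$ into a smooth tamed structure.
\end{lemma}

\begin{proof}
For $\alpha_r\neq0$, the admissible $\beta_r$ form an open half-plane. A partition of unity in $r$ therefore extends the two given paths $\beta_r$ across $[r_0,r_1]$.
\end{proof}

In particular, an exit and an entrance with $F=0$ and the same constant $\alpha$ can always be joined.

\section{Construction of the $6$--manifolds}\label{sec:six}

We build a cobordism from $S\times S^1$ to itself out of four K\"ahler pieces, and then close up a chain of such cobordisms.

\subsection{A conic bundle}

Choose $\omega_1\in\Pi$ such that $[\omega_1]/2\pi$ is integral, $\int_S\omega_1\wedge h>0$, and $\omega_1$ is \emph{not} proportional to $h$. Let $\tau\in\Pi$ be determined by $\tau\wedge\omega_1=0$, $\tau^2=\sigma^2$ and positivity of the basis $(\omega_1,\tau)$. Thus
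$$
h=a_0\omega_1+c_0\tau,\qquad a_0>0,\quad c_0\neq0 .
$$
Hyperk\"ahler rotation about $\sigma$ gives a complex structure on $S$ for which $\omega_1$ is K\"ahler and $\sigma+i\tau$ is holomorphic. We use this complex structure in the present subsection.

After multiplying $\omega_1$ by a positive integer, there is a very ample Hermitian line bundle $L$ with curvature $-i\omega_1$. Choose a holomorphic section $s$, with $|s|\leq1$, vanishing transversally along a connected curve $C$. Define
$$
N^\infty=\{(x,u,v):x\in S,\ u\in\C,\ v\in L_x,\ uv=s(x)\},\qquad\pi(x,u,v)=x .
$$
This is a smooth complex threefold. The Poincar\'e residue gives it a nowhere vanishing holomorphic $3$--form $\Omega$, equal to $\frac{du}u\wedge(\sigma+i\tau)$ where $u\neq0$. Where $v\ne0$ it equals $-\frac{dv}v\wedge(\sigma+i\tau)$, in any holomorphic trivialisation of $L$.

Put $d^c=i(\bar\partial-\partial)$, so that $d^c\log|u|=d\arg u$. On $L\setminus0$ the form $\theta_K=-d^c\log|v|$ is pulled back from the unit circle bundle $K$, and $d\theta_K=\omega_1$. Thus $K$ is a $5$--dimensional analogue of the Calabi-Yau links of \cite{CRS}. Where $u\neq0$ and $v\neq0$ respectively,
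\begin{equation}\label{eq:rho}
\Im\Omega=d\arg u\wedge\sigma+d\log|u|\wedge\tau,\qquad
\Im\Omega=\theta_K\wedge\sigma-d\log|v|\wedge\tau .
\end{equation}

\begin{lemma}\label{lem:kahler}
Fix $R$ sufficiently large and let $N=\{|u|,|v|\leq3R\}\subset N^\infty$. For all sufficiently large $a>9R^2$, there is a K\"ahler form $\kappa$ on $N$, invariant under $(u,v)\mapsto(e^{it}u,e^{-it}v)$, such that
$$
\kappa=a\omega_1+d|u|^2\wedge d\arg u\ \text{ on }\{|u|\geq2R\},\qquad
\kappa=d\big((a-|v|^2)\theta_K\big)\ \text{ on }\{|v|\geq2R\}.
$$
Moreover $N$ is simply connected, with boundary $(S\times S^1)\sqcup K$.
\end{lemma}

\begin{proof}
Take a cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
$$
\Phi=\tfrac12\chi(|v|/R)\,|u|^2+\tfrac12\chi(|u|/R)\,|v|^2,\qquad\kappa=a\omega_1+dd^c\Phi .
$$
Since $|u||v|\leq1$, the regions $|u|\geq R$ and $|v|\geq R$ are disjoint, and the two formulae follow.

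We claim that $dd^c\Phi$ is positive on $\ker d\pi$. Where $|u|,|v|\leq R$, the function $\Phi$ is strictly plurisubharmonic on each vector space $\C\oplus L_x$. Where $|u|\geq R$, the fibre of $\pi$ has coordinate $u$, and
$$
\Phi=\tfrac12|u|^2+\tfrac12\chi(|u|/R)\,|s(x)|^2|u|^{-2}
$$
has Laplacian $2+O(R^{-4})$ in $u$. The region $|v|\geq R$ is symmetric, so the claim holds for large $R$. The form $\pi^*\omega_1$ is semipositive with kernel $\ker d\pi$. By compactness, $\kappa$ is positive on $N$ for large $a$.

The complement of the divisor $\{u=0\}$ in $N^\infty$ is $S\times\C^*$. Hence $\pi_1(N^\infty)$ is generated by a $u$--circle, which bounds a disc in $\{v=0\}$ over any $x\in C$. Finally, $N^\infty$ is obtained from $N$ by attaching two infinite collars.
\end{proof}

\subsection{Gluing to the complex conjugate}

For large $b$, put $a=ba_0$ and $c=bc_0$, so that $a\omega_1+c\tau=bh$. Given signs $\epsilon,\delta$, let $N(\epsilon,\delta)$ denote $N$ with the closed forms
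\begin{equation}\label{eq:signs}
\omega=\epsilon\kappa+c\tau,\qquad\rho=\delta\Im\Omega .
\end{equation}
The form $\tau$ is the imaginary part of a $(2,0)$--form on $N$, so it vanishes on complex lines. Hence $\omega(w,\epsilon Jw)=\kappa(w,Jw)>0$ for $w\neq0$, and \eqref{eq:signs} is a tamed structure. By \eqref{eq:rho} and Lemma \ref{lem:kahler}, both collars are necks, with the following data:
$$
\begin{array}{c|ccccc}
&\theta&F&r&\alpha_r&\beta_r\\\hline
|u|\geq2R&\delta\,d\arg u&0&\epsilon\delta|u|^2&\epsilon a\omega_1+c\tau&\epsilon\tau/(2|u|^2)\\
|v|\geq2R&\delta\,\theta_K&\delta\omega_1&\epsilon\delta(a-|v|^2)&r\delta\omega_1+c\tau&\epsilon\tau/(2|v|^2)
\end{array}
$$
If $\epsilon\delta=1$, the $v$--collar is an entrance and the $u$--collar an exit. If $\epsilon\delta=-1$, the roles are reversed. We join four copies, each exit to the next entrance, over the identity of $S$:
\begin{equation}\label{eq:block}
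B:\qquad N(+,-)\ \xrightarrow{\ K\ }\ N(-,-)\ \xrightarrow{\ S\times S^1\ }\ N(-,+)\ \xrightarrow{\ K\ }\ N(+,+).
\end{equation}

Let us check the hypotheses of Lemma \ref{lem:glue}. At each junction along $K$, both sides have the same $\delta$, hence the same $\theta$. Their boundaries lie at $r_0=-(a-9R^2)$ and $r_1=a-9R^2$. The common path $\alpha_r=r\delta\omega_1+c\tau$ avoids the origin \emph{because $c\neq0$}; this is the purpose of the term $c\tau$. At the middle junction, we match the connections by $\arg u\mapsto-\arg u$. Both sides have $F=0$ and $\alpha=-a\omega_1+c\tau$.

The resulting \emph{block} $B$ has a tamed structure, whose entrance and exit both have $F=0$ and $\alpha=bh$. It is simply connected, by van Kampen's theorem. The projections patch to a map $\pi\colon B\to S$. The actions $(u,v)\mapsto(e^{i\delta t}u,e^{-i\delta t}v)$ patch to a circle action preserving $\pi$, $\omega$ and $\rho$, since on each collar $\theta$ takes the value $1$ on the generator.

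\begin{lemma}\label{lem:transport}
The inclusions of $S\times\{\mathrm{pt}\}$ at the two ends of $B$ induce the same map on
$$
C^\perp=\{y\in H_2(S;\R):y\cdot[C]=0\}.
$$
\end{lemma}

\begin{proof}
Put $U=S\setminus C$. Since $C$ is connected and $[C]\neq0$, the exact sequences of the pair $(S,U)$ show that $H^1(U;\Z)=0$, and that $H_2(U;\R)$ has image $C^\perp$. Over $U$ the map $\pi$ is a bundle of annuli, whose fundamental groups are generated by the circle orbits. Two sections are thus homotopic when their difference class in $H^1(U;\Z)$ vanishes. So the two inclusions are homotopic on $U$.
\end{proof}

\subsection{The caps}

We return to the original complex structure of $S$. Let $A=\{w\in\C:\frac12\leq|w|\leq2\}$. The involution $(x,w)\mapsto(\iota x,1/w)$ of $S\times A$ preserves
$$
bh+d\log|w|\wedge d\arg w\qquad\text{and}\qquad\frac{dw}w\wedge(\sigma+i\tau_0).
$$
The quotient has transverse $A_1$ singularities along two compact curves, over $w=\pm1$. Let $W$ be its blow-up along these curves, with exceptional divisor $E$.

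This resolution is crepant, so the $3$--form becomes a holomorphic volume form on $W$. There is also a K\"ahler form on $W$ equal to the given one away from a small neighbourhood of $E$, by the usual argument. Namely, the pullback of the orbifold form has continuous local potentials. Adding a small multiple of a curvature form of $\mathcal O(-E)$, supported near $E$ and positive on the exceptional fibres, makes these potentials strictly plurisubharmonic. Richberg's regularisation \cite{Ric} then smooths them near $E$.

Thus $W$ has a tamed structure. Its collar is a neck with
$$
\theta=d\arg w,\qquad r=\log|w|,\qquad\alpha=bh,\qquad\beta=\tau_0 .
$$
It is an exit when described near $|w|=2$, and an entrance when described near $|w|=\frac12$. So $W$ can be attached at either end of a block.

\begin{lemma}\label{lem:cap}
The cap $W$ is simply connected, and the inclusion $i$ of $S\times\{\mathrm{pt}\}$ in its boundary satisfies $i_*\PD[\tau_0]=0$.
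\end{lemma}

\begin{proof}
The orbifold is the quotient of the universal cover of $S\times A$ by an infinite dihedral group. This group is generated by two involutions with fixed points. By Armstrong's theorem \cite{Arm}, the fundamental group of the quotient is the acting group modulo the subgroup generated by elements with fixed points, so it is trivial. The resolution replaces the normal cones $\C^2/\pm1$ by copies of $T^*S^2$, which does not change $\pi_1$.

A path in $A\setminus\{\pm1\}$ from $w$ to $1/w$ gives a homotopy from $i$ to $i\circ\iota$. As $\iota_*\PD[\tau_0]=-\PD[\tau_0]$, the second claim follows.
\end{proof}

\subsection{Degeneracy of the cubic form}\label{sec:cubic}

Join two caps and $n$ blocks by necks with $\alpha=bh$:
$$
X_n=W\cup B\cup\dots\cup B\cup W .
$$
This is a compact manifold without boundary, with a tamed structure. It is simply connected, by van Kampen's theorem. In the interior of each of the $n+1$ new necks, choose a copy $S_j$ of $S\times\{\mathrm{pt}\}$, oriented as $S$, with inclusion $i_j$, $0\leq j\leq n$.

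Fix $x\in C$. The cylinder over $x$ in the $j$th neck meets $S_j$ transversally in one point. Each of its boundary circles bounds a disc in the adjacent piece: in $N$, the disc $\{v=0\}$ over $x$, and in $W$, one provided by Lemma \ref{lem:cap}. We obtain spherical classes $\Sigma_j$ with
\begin{equation}\label{eq:spheres}
\Sigma_j\cdot S_j=1,\qquad\Sigma_j\cdot S_l=0\quad(l\neq j).
\end{equation}
Hence the $[S_j]$ are linearly independent, $b_2(X_n)\geq n+1$, and
$$
e=\PD[S_0]-\PD[S_n]
$$
is primitive.

By Lemma \ref{lem:transport}, $i_{0*}$ and $i_{n*}$ agree on the hyperplane $C^\perp$. By Lemma \ref{lem:cap}, both vanish on $\PD[\tau_0]$. That class lies outside $C^\perp$, because
$$
\PD[\tau_0]\cdot[C]=\frac1{2\pi}\int_S\tau_0\wedge\omega_1\neq0 ,
$$
as $\omega_1$ is not proportional to $h$. So $i_{0*}=i_{n*}$ on $H_2(S;\R)$, and dually $i_0^*=i_n^*$ on $H^2(X_n;\R)$. For all $x,y\in H^2(X_n;\R)$ it follows that
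\begin{equation}\label{eq:degenerate}
\int_{X_n}e\cup x\cup y=\int_Si_0^*x\cup i_0^*y-\int_Si_n^*x\cup i_n^*y=0 .
\end{equation}
Poincar\'e duality gives $e\cup x=0$. On a compact K\"ahler threefold, multiplication by the K\"ahler class is injective on $H^2$. This proves Theorem \ref{thm:six}.

\section{Symmetries of closed $\G$--structures}\label{sec:sym}

We first prove the bound of Theorem \ref{thm:bochner}, and then realise its two exceptions.

\subsection{Commuting automorphisms}

Let $\varphi$ be a closed $\G$--structure on a compact manifold $M$, and $\ft$ the Lie algebra of vector fields preserving it. These are Killing fields. We recall from \cite{PR} why $\ft$ is abelian. For $Z=[X,Y]$, the form $Z\lrcorner\varphi=\mathcal L_X(Y\lrcorner\varphi)$ is exact. Hence $\int_M(Z\lrcorner\varphi)^2\wedge\varphi$ vanishes, and this integral is a nonzero multiple of $\|Z\|_{L^2}^2$.

The identity component of $\Aut(M,\varphi)$ is therefore a torus $T^k$ acting effectively, so $k\leq7$. For $X,Y\in\ft$, the invariant $1$--form
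$$
\lambda_{XY}=\varphi(X,Y,\cdot)
$$
is closed. A primitive would be a multi-moment map in the sense of Madsen and Swann \cite{MS}. We show that none exists.

\begin{proposition}\label{prop:nonexact}
If $X,Y\in\ft$ are linearly independent, then $\lambda_{XY}$ is not exact.
\end{proposition}

\begin{proof}
Suppose that $\lambda_{XY}=d\mu$, and let $p$ be a maximum of $\mu$. Since $|\lambda_{XY}|=|X\wedge Y|$, the vectors $X_p,Y_p$ are dependent. After a change of basis of determinant one, we may assume $X_p=0$. In normal coordinates at $p$ we then have $X=Ax$, with $0\neq A\in\mathfrak g_2$.

Suppose first that $y=Y_p\neq0$. From $[X,Y]=0$ we get $Ay=0$, so the image of $A$ is orthogonal to $y$. The Hessian of $\mu$ at $p$ is
$$
(x,x')\longmapsto\varphi_p(Ax,y,x'),
$$
which is therefore nonzero. It is trace-free, because $\mathfrak g_2\subset\Lambda^2$ is orthogonal to $y\lrcorner\varphi_p$. So it has a positive eigenvalue, which is impossible at a maximum.

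Suppose now that $Y_p=0$, so that $Y=A'x$. The matrices $A,A'$ are skew, commuting and independent. Putting them simultaneously in block diagonal form shows that $Ax,A'x$ are independent for generic $x$. Thus
$$
d\mu=\varphi_p(Ax,A'x,\cdot)+O(|x|^3)
$$
has a nonzero quadratic term. The expansion of $\mu-\mu(p)$ begins with a nonzero cubic, which is again impossible at a maximum.
\end{proof}

\subsection{A Bochner bound}

\begin{proposition}\label{prop:bound}
One has $b_1(M)\geq k-1$, and $b_1(M)\geq k$ if $k\geq3$.
\end{proposition}

\begin{proof}
We may assume $k\geq2$. Fix an inner product on $\ft$, and let $\ell$ be the tautological line bundle on $\mathbb P(\ft)=\R\mathbb P^{k-1}$. By Proposition \ref{prop:nonexact}, the map $X\otimes Y\mapsto[\lambda_{XY}]$ embeds $\ell\otimes\ell^\perp\cong T\R\mathbb P^{k-1}$ in the trivial bundle with fibre $H^1(M;\R)$. Hence $b_1\geq k-1$. If equality holds, then $\R\mathbb P^{k-1}$ is parallelisable, and its Stiefel--Whitney classes force $k$ to be a power of $2$. As $k\leq7$, it remains to exclude $(k,b_1)=(4,3)$.

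Assume that we are in this case. For a closed invariant $1$--form $\alpha$ and $X\in\ft$, the function $\alpha(X)$ is constant and depends only on $[\alpha]$. Given $X\neq0$, every class has the form $[\lambda_{XY}]$, and $\lambda_{XY}(X)=0$. Therefore
\begin{equation}\label{eq:periods}
\alpha(X)=0\quad\text{for every closed invariant $1$--form $\alpha$ and every }X\in\ft .
\end{equation}
Taking $\alpha=\lambda_{YZ}$ shows that $\varphi$ vanishes on the orbits.

Next, the action is locally free. Indeed, a nonzero isotropy algebra $\mathfrak h$ is an abelian subalgebra of $\mathfrak g_2$, so it has dimension $1$ or $2$. It annihilates the tangent space of the orbit, which has dimension $4-\dim\mathfrak h$. A Cartan subalgebra of $\mathfrak g_2$ annihilates only a line, and the kernel of a nonzero element of $\mathfrak g_2$ is a line or an associative $3$--plane. The orbit would thus be associative, although $\varphi$ vanishes on it.

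So $Q=M/T^4$ is a compact oriented $3$--orbifold, and $b_2(Q)=b_1(Q)\leq b_1(M)=3$. Let $\Theta$ be a $\ft$--valued connection form. The map $\ft^*\to H^2(Q;\R)$, $f\mapsto[d(f\circ\Theta)]$, has a nonzero element $f$ in its kernel. Write $d(f\circ\Theta)=d\zeta$ with $\zeta$ basic. Then $\alpha=f\circ\Theta-\zeta$ is closed and invariant, and $\alpha(X)=f(X)$. This contradicts \eqref{eq:periods}.
\end{proof}

\subsection{Examples: the two exceptional cases}

Let $M_n\to X_n$ be the circle bundle with Euler class $e$. By Theorem \ref{thm:six} and Proposition \ref{prop:bundle}, it carries an invariant closed $\G$--structure. Since $e(\Sigma_0)=1$, the boundary map $\pi_2(X_n)\to\pi_1(S^1)$ is onto, and $M_n$ is simply connected. The Gysin sequence gives $b_2(M_n)=b_2(X_n)-1\geq n$. This proves Theorem \ref{thm:main}. By Proposition \ref{prop:bound}, these examples have $(k,b_1)=(1,0)$.

For the second case, construct another block $B'$ from a form $\omega_1'$ not proportional to $\omega_1$, with curve $C'$. Take $b$ large enough for both blocks. In the definition of $X_n$, replace the two caps by one copy of $B'$, which closes the chain into a ring $X_n'$. Then $\pi_1(X_n')=\Z$, and the tamed structure is invariant under a global circle action.

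Define $S_j$, $\Sigma_j$ and $e$ as in Section \ref{sec:cubic}, so that \eqref{eq:spheres} still holds. Apply Lemma \ref{lem:transport} along the two sides of the ring. The maps $i_{0*}$ and $i_{n*}$ agree on the distinct hyperplanes $C^\perp$ and $C'^\perp$, hence everywhere. As in \eqref{eq:degenerate}, we get $e\cup[\omega]=0$.

To lift the action, we describe the bundle directly. Take trivial Hermitian line bundles over $B'$ and over the chain of $n$ blocks. Identify them over both junctions $S\times S^1$ by the transition function $(x,z)\mapsto z$. The section $1$ over $B'$ extends across the two connecting necks as $(1-t)z+t$, $0\leq t\leq1$, and then as $1$. It vanishes transversally on one copy of $S$ in each neck. The signs are opposite, because $t$ increases with $r$ in one neck and decreases in the other. So the Euler class is $\pm e$, and the circle action lifts, with weight $0$ over $B'$ and weight $1$ over the chain.

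By Proposition \ref{prop:bundle}, the unit circle bundle $M_n'$ has a $T^2$--invariant closed $\G$--structure. As before, $\pi_1(M_n')=\Z$ and $b_2(M_n')\geq n$. Proposition \ref{prop:bound} gives $(k,b_1)=(2,1)$, which completes the proof of Theorem \ref{thm:bochner}.

\begin{remark}
The structures of Theorem \ref{thm:main} cannot be deformed to torsion-free ones, even if the symmetry is given up. The class $\PD[S_0]$ has square zero, and by \eqref{eq:spheres} its pullback $x\in H^2(M_n;\R)$ is nonzero. For a torsion-free $\varphi$ on a compact simply connected manifold, however, $\int x^2\cup[\varphi]\neq0$ for every $x\neq0$ \cite[\S10.2]{Joy}. Compare the discussion in \cite{MM}.
\end{remark}

\section*{Afterword: compatible pairs and exact structures}

The pairs of Theorem \ref{thm:six} are tamed, but the term $c\tau$ in \eqref{eq:signs} makes $\omega\wedge\rho$ nonzero. We do not know whether $X_n$ admits a tamed structure with $\omega\wedge\rho=0$, the compatibility condition of \cite{CT}.

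The method gives no information on exact $\G$--structures, and so none on $S^7$. Indeed, for a nonzero $X\in\ft$ the integral $\int_M(X\lrcorner\varphi)^2\wedge\varphi$ is nonzero, so a continuous symmetry forces $[\varphi]\neq0$.

\begin{thebibliography}{McD}

\bibitem[AS]{AS} V. Apostolov and S. Salamon, \emph{K\"ahler reduction of metrics with holonomy $\G$}, Comm. Math. Phys. 246 (2004).

\bibitem[Arm]{Arm} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968).

\bibitem[CRS]{CRS} O. Calvo-Andrade, L. O. Rodr\'iguez D\'iaz and H. N. S\'a Earp, \emph{Gauge theory and $\G$--geometry on Calabi-Yau links}, Rev. Mat. Iberoam. 36 (2020).

\bibitem[CT]{CT} D. Conti and A. Tomassini, \emph{Special symplectic six-manifolds}, arXiv:math/0601002.

\bibitem[Don]{Don} S. Donaldson, \emph{Remarks on $\G$--manifolds with boundary}, arXiv:1802.09694.

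\bibitem[FHN]{FHN} L. Foscolo, M. Haskins and J. Nordstr\"om, \emph{Complete non-compact $\G$--manifolds from asymptotically conical Calabi-Yau $3$--folds}, arXiv:1709.04904.

\bibitem[FP]{FP} J. Fine and D. Panov, \emph{The diversity of symplectic Calabi-Yau six-manifolds}, arXiv:1108.5944.

\bibitem[FR]{FR} A. Fino and A. Raffero, \emph{Recent results on closed $\G$--structures}, arXiv:2006.13931.

\bibitem[FS]{FS} A. Fino and F. Salvatore, \emph{Closed $\mathrm{SL}(3,\C)$--structures on nilmanifolds}, arXiv:2009.12893.

\bibitem[Huy]{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem[Joy]{Joy} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem[KL]{KL} A. Kovalev and N.-H. Lee, \emph{K3 surfaces with non-symplectic involution and compact irreducible $\G$--manifolds}, Math. Proc. Cambridge Philos. Soc. 151 (2011).

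\bibitem[Kot]{Kot} D. Kotschick, \emph{Free circle actions with contractible orbits on symplectic manifolds}, Math. Z. 252 (2006).

\bibitem[Kov]{Kov} A. Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. 565 (2003).

\bibitem[McD]{McD} D. McDuff, \emph{The moment map for circle actions on symplectic manifolds}, J. Geom. Phys. 5 (1988).

\bibitem[MM]{MM} L. Mart\'in-Merch\'an, \emph{Closed $\G$ structures on compact manifolds satisfying the known topological obstructions to holonomy $\G$ metrics}, arXiv:2508.12658.

\bibitem[MS]{MS} T. B. Madsen and A. Swann, \emph{Multi-moment maps}, Adv. Math. 229 (2012).

\bibitem[PR]{PR} F. Podest\`a and A. Raffero, \emph{On the automorphism group of a closed $\G$--structure}, arXiv:1801.06674.

\bibitem[Ric]{Ric} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968).

\bibitem[Tol]{Tol} S. Tolman, \emph{Non-Hamiltonian actions with isolated fixed points}, Invent. Math. 210 (2017).

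\bibitem[YZ]{YZ} C. Yao and Z. Zhou, \emph{Closed $\G$--structures with $\mathbb T^3$--symmetry and hypersymplectic structures}, arXiv:2601.13747.

\end{thebibliography}

\end{document}
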